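\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\up}{\underline{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
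\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{On the dimension of families of curves on Frobenius split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth projective $F$-split variety, every dominant component of the space of rational curves has the expected dimension, although it may contain no free curve. For maps from a fixed curve of any genus, and for sections of fibrations whose generic fibre is an $F$-split Fano variety, the dimension is the expected one up to an error bounded independently of the degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rational curves on a smooth projective variety $X$ of dimension $n$ are parametrised by the scheme $\Hom(\bP^1,X)$. If $M$ is one of its irreducible components and $-K_X\cdot M$ is the anticanonical degree of the curves in $M$, then deformation theory gives $\dim M\geq -K_X\cdot M+n$. This number is called the \textit{expected dimension}. Over the complex numbers it is attained whenever $M$ is \textit{dominant}, that is, whenever its curves sweep out a dense subset of $X$.

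\begin{theorem}[{see \cite[II.1.7, II.3.10]{Kol}}]\label{t-char0}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic zero, and let $M$ be a dominant component of $\Hom(\bP^1,X)$. Then a general $f\in M$ is free, i.e.\ $f^*T_X$ is globally generated, and
\[
\dim M=-K_X\cdot M+n.
\]
\end{theorem}

This equality underlies most dimension counts for rational curves. It also accounts for the exponent in Manin's conjecture over function fields, where the degree plays the role of the height (see \cite{LT}).

The proof of Theorem \ref{t-char0} uses generic smoothness, and both conclusions fail in every characteristic $p>0$, even for Fano varieties (Example \ref{e-wild}). The dimension formula has been recovered for special classes of varieties, each time by a different method. Tyomkin treats toric surfaces using tropical geometry (\cite{Tyo}). Beheshti, Lehmann, Riedl and Tanimoto treat del Pezzo surfaces away from some small characteristics (\cite{BLRT}). Browning and Sawin use the circle method for hypersurfaces of degree less than $p$ whose dimension is exponentially large in the degree (\cite{BS}). When $K_X$ is trivial the formula says that $X$ is not uniruled, and this was proved for $F$-split $X$ by Patakfalvi and Zdanowicz (\cite{PZ}). On the existence side, Jovinelly, Lehmann and Riedl have recently shown that globally $F$-regular varieties are rationally chain connected (\cite{JLR}).

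We show that a Frobenius splitting is enough for the dimension formula, with no condition on $p$, on $n$, or on the degree. To our knowledge, no general criterion of this kind was available.

\begin{theorem}[see Theorem \ref{t-main}]\label{t-main-intro}
Let $X$ be a smooth projective $F$-split variety of dimension $n$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item[(a)] Every dominant component $M$ of $\Hom(\bP^1,X)$ satisfies
\[
\dim M=-K_X\cdot M+n.
\]
\item[(b)] If $C$ is a smooth projective curve of genus $g$, every dominant component $M$ of $\Hom(C,X)$ satisfies
\[
-K_X\cdot M+n(1-g)\leq \dim M\leq -K_X\cdot M+n+\max\{0,2g-3\}.
\]
\end{enumerate}
The same holds for curves in the smooth locus of a projective globally $F$-regular variety.
\end{theorem}

In particular, for the reductions of a complex Fano variety the formula holds outside a proper closed set of primes which does not depend on the degree of the curves (Corollary \ref{c-reduction}). Spreading out Theorem \ref{t-char0} only handles finitely many degrees at a time.

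There is also a version for rational points over a function field, which are the sections of a fibration over a curve.

\begin{theorem}[see Theorem \ref{t-sections}]\label{t-sections-intro}
Let $\pi\colon X\to C$ be a fibration from a smooth projective variety onto a smooth projective curve, over an algebraically closed field of characteristic $p>0$. Assume that the generic fibre $X_\eta$ is $F$-split and that $H^1(X_\eta,\cO_{X_\eta})=0$. Then there is a constant $c$ such that every dominant component $M$ of the space of sections of $\pi$ satisfies
\[
\lvert\, \dim M+K_{X/C}\cdot M\,\rvert\leq c.
\]
\end{theorem}

The vanishing assumption holds when $X_\eta$ is a smooth $F$-split Fano variety, by Kodaira vanishing for $F$-split varieties (\cite{MR}).

The first conclusion of Theorem \ref{t-char0} does not survive. For every $p$ we give a smooth globally $F$-regular surface with a dominant component of $\Hom(\bP^1,X)$ that is generically non-reduced and contains no free curve (Proposition \ref{p-nonfree}). Thus Theorem \ref{t-main-intro} cannot be proved by computing tangent spaces.

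\subsection{Proof idea}

We begin with a well-known example of what can go wrong without a splitting.

\begin{example}\label{e-wild}
Let $X\subseteq \bP^p\times\bP^p$ be the hypersurface $\sum_{i=0}^p x_iy_i^p=0$. It is a smooth Fano variety of dimension $n=2p-1$, with $-K_X=\cO_X(p,1)$. The reduced fibres of the first projection are hyperplanes in $\bP^p$. The maps of degree $d$ from $\bP^1$ to these hyperplanes form a dominant family of dimension $pd+n$, while the expected dimension is $d+n$.
\end{example}

Let $\mu\colon M\times C\to X$ be the evaluation map of a dominant family. If $\mu$ is separable, its Jacobian $\mu^*\omega_X\to\Omega^n_{M\times C}$ is non-zero, and one can bound $\dim M$ by counting zeros of its coefficients along $C$. If $\mu$ is inseparable the Jacobian vanishes. Our plan is to divide it by a power of $p$.

\begin{itemize}
\item[\textbf{(1)}] \textbf{The volume form.}
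A splitting is given by a section $\sigma$ of $\omega_X^{1-q}$, where $q$ is a power of $p$. Its root $\sigma^{1/(1-q)}$ is a multivalued volume form on $\{\sigma\neq0\}$. This form is fixed by a power of the Cartier operator, so it is logarithmic.

\item[\textbf{(2)}] \textbf{Lifting modulo $p^r$.}
The obstructions to lifting the volume form to a logarithmic de Rham--Witt form lie in $H^1(X,\bF_q)$. They disappear on a finite \'etale cover of $X$.

\item[\textbf{(3)}] \textbf{The divided Jacobian.}
For large $r$ the lifted form has non-zero pull-back under $\mu$. Dividing by the largest possible power of $p$ and reducing modulo $p$ gives a non-zero map $J\colon \mu^*\omega_X\to\Omega^n$. It is regular because logarithmic forms have only simple poles. Like the true Jacobian, it satisfies $J\wedge\mu^*\Omega^1_X=0$.

\item[\textbf{(4)}] \textbf{Counting zeros.}
In a suitable basis, the last identity forces a non-zero coefficient of $J$ to vanish at $\dim M-n$ or more points of $C$. The degree of this coefficient then bounds $\dim M$.
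\end{itemize}

Witt vector cohomology is used in \cite{PZ} to deal with inseparable unirulings when $K_X$ is trivial. Steps (2) and (3) extend that idea to forms with poles. The main additional point is that the order of the poles can still be controlled after the division.

\section{Preliminaries}

\subsection{Conventions and notation}

We work over an algebraically closed field $k$ of characteristic $p>0$.

\begin{itemize}
\item A \textit{variety} is an integral separated $k$-scheme of finite type. A \textit{fibration} is a projective morphism of varieties $\pi\colon X\to C$ with $\pi_*\cO_X=\cO_C$.
\item We denote by $F$ the absolute Frobenius, and we write $q=p^e$ with $e\geq 1$. An additive map $\phi$ is \textit{$q^{-1}$-linear} if $\phi(a^qh)=a\phi(h)$.
\item Sheaves and cohomology are taken on the small \'etale site. For quasi-coherent sheaves this gives the usual cohomology.
\item An \textit{\'etale cover} is a finite \'etale morphism of varieties. In particular it is connected and surjective.
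\item $C$ is a smooth projective curve of genus $g$. The Cartier operator is denoted by $\mathsf{C}$.
\end{itemize}

\subsection{Families of curves}

Let $V$ be a smooth quasi-projective variety of dimension $n$. A \textit{family} is an integral locally closed subscheme $M\subseteq\Hom(C,V)$, for example an irreducible component with its reduced structure. It is \textit{dominant} if the evaluation map $\mu\colon M\times C\to V$ is dominant. For a Cartier divisor $L$ on $V$ we write $L\cdot M$ for the degree of $f^*L$, where $f\in M$.

\begin{theorem}[{\cite[I.2.15, II.1.7]{Kol}}]\label{t-deformation}
The tangent space of $\Hom(C,V)$ at $f$ is $H^0(C,f^*T_V)$, and every irreducible component $M$ has dimension at least $-K_V\cdot M+n(1-g)$. Given a morphism $V\to C$, every irreducible component $M$ of its space of sections has dimension at least $-K_{V/C}\cdot M+(n-1)(1-g)$.
\end{theorem}

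\subsection{Frobenius splittings}

A \textit{splitting} of an $\bF_p$-scheme $X$ is an $\cO_X$-linear map $\phi\colon F^e_*\cO_X\to\cO_X$ with $\phi(1)=1$. If one exists, $X$ is \textit{$F$-split}. We regard $\phi$ as a $q^{-1}$-linear endomorphism of $\cO_X$. Since Frobenius commutes with \'etale base change, $\phi$ extends uniquely to every scheme \'etale over $X$. A normal variety $X$ is \textit{globally $F$-regular} if for every effective divisor $H$ there is a splitting which extends to a map $F^e_*\cO_X(H)\to\cO_X$.

\begin{definition}
A splitting $\phi$ of a normal variety $X$ is \textit{adapted} if it extends to $F^e_*\cO_X(H)\to\cO_X$ for some effective Cartier divisor $H$ whose support contains the singular locus of $X$.
\end{definition}

Every splitting of a smooth variety is adapted, with $H=0$. Every projective globally $F$-regular variety has an adapted splitting. The pull-back of an adapted splitting to an \'etale cover is adapted.

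Let $V$ be a smooth variety. Duality for Frobenius gives an isomorphism $F^e_*\omega_V^{1-q}\simeq\cHom(F^e_*\cO_V,\cO_V)$, which we write as $\sigma\mapsto\phi_\sigma$ (see \cite[Section 1.3]{BrK} and \cite{SS}). If $\theta$ is a local generator of $\omega_V$ and $\sigma=s\theta^{1-q}$, then
\begin{equation}\label{e-duality}
\phi_\sigma(h)\,\theta=\mathsf{C}^e(hs\theta).
\end{equation}
The same formula matches rational sections of $\omega_V^{1-q}$ with $q^{-1}$-linear endomorphisms of $k(V)$. For an effective divisor $D$, we have $\phi_\sigma(\cO_V(D))\subseteq\cO_V$ if and only if $\Div(\sigma)\geq D$.

\subsection{Logarithmic de Rham--Witt sheaves}

Let $Y$ be a smooth variety and let $W_r\Omega^\bullet_Y$ be its de Rham--Witt complex (\cite{Ill}). We denote by $\nu^i_r\subseteq W_r\Omega^i_Y$ the subsheaf generated \'etale locally by the products
\[
\dlog[a_1]\cdots\dlog[a_i],\qquad a_1,\dots,a_i\in\cO_Y^\times.
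\]
It is a sheaf of $\bZ/p^r$-modules. We have $\nu^i_1\subseteq\Omega^i_Y$, and we set $\nu_0^i=0$. These sheaves have products and pull-backs along arbitrary morphisms of $\bF_p$-schemes. From the generators we see that $F^*$ acts on $\nu^i_r$ as multiplication by $p^i$.

\begin{theorem}\label{t-logDRW}
Let $Y$ be a smooth variety of dimension $n$.
\begin{enumerate}
\item[(a)] \textup{(\cite[Lemme 3]{CSS})} For all $i,r,s$ there is an exact sequence
\[
0\to\nu^i_s\xrightarrow{\ \up^r\ }\nu^i_{r+s}\longrightarrow\nu^i_r\to0,
\]
where the second map is the restriction, and $\up^r$ lifts a section locally and multiplies it by $p^r$.
\item[(b)] \textup{(\cite[0.2.4.2]{Ill}, \cite[Lemme 2]{CSS})} The sequence $0\to\nu^n_1\to\omega_Y\xrightarrow{1-\mathsf{C}}\omega_Y\to0$ is exact.
\item[(c)] \textup{(\cite[Theorem 2.1]{BlK})} Every section of $\nu_1^i$ over $\Spec k(Y)$ is a finite sum of forms $\dlog a_1\wedge\dots\wedge\dlog a_i$ with $a_j\in k(Y)^\times$.
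\end{enumerate}
\end{theorem}

By (a) we have $\nu^i_r=0$ for $i>n$. The maps $\up^r$ commute with pull-backs and with multiplication by $\dlog[a]$.

We will need coefficients in $\Lambda_r\coloneqq W_r(\bF_q)$. Set
\[
\cN^i_r\coloneqq\nu^i_r\otimes_{\bZ/p^r}\Lambda_r.
\]
Pull-backs act on the first factor. As $\Lambda_r$ is free over $\bZ/p^r$, part (a) and the properties just listed hold for $\cN^i_r$ as well.

\begin{lemma}\label{l-coefficients}
Multiplication gives an injection $\cN^i_1\to\Omega^i_Y$. For $n=\dim Y$, the sequence
\[
0\to\cN^n_1\to\omega_Y\xrightarrow{1-\mathsf{C}^e}\omega_Y\to0
\]
is exact.
\end{lemma}

\begin{proof}
Consider the isomorphism
\[
\Omega^i_Y\otimes_{\bF_p}\bF_q\simeq\bigoplus_{j\in\bZ/e}\Omega^i_Y,\qquad \alpha\otimes a\mapsto\bigl(a^{p^{-j}}\alpha\bigr)_j.
\]
Sections of $\nu_1^i$ are closed and fixed by $\mathsf{C}$. Hence a section $(x_j)$ of $\cN^i_1$ satisfies $x_j=\mathsf{C}x_{j-1}$, and it is determined by $x_0$. This proves injectivity. For $i=n$, tensoring Theorem \ref{t-logDRW}(b) with $\bF_q$ shows that $(x_j)\mapsto(x_j-\mathsf{C}x_{j-1})$ is surjective with kernel $\cN^n_1$. The preimages of $(y,0,\dots,0)$ are the tuples $(x_0,\mathsf{C}x_0,\dots,\mathsf{C}^{e-1}x_0)$ with $x_0-\mathsf{C}^ex_0=y$, which gives the exact sequence.
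\end{proof}

\section{The volume form of a splitting}

In this section we carry out Steps (1) and (2). We allow $\sigma$ to have poles, as this is needed for fibrations.

\subsection{Split data}

\begin{definition}
A \textit{split datum} is a triple $(V,U,\sigma)$ where
\begin{itemize}
\item $V$ is a smooth variety of dimension $n$ and $U\subseteq V$ is a dense open subset,
\item $\sigma$ is a rational section of $\omega_V^{1-q}$ which is regular and nowhere zero on $U$,
\item the map $\phi\coloneqq\phi_\sigma$ satisfies $\phi(1)=1$.
\end{itemize}
We set $\Delta\coloneqq\Div(\sigma)/(q-1)$.
\end{definition}

Given a split datum, let $\bL\subseteq\omega_U$ be the \'etale subsheaf of forms $\alpha$ such that $\alpha^{\otimes q}\otimes\sigma=\alpha$. Writing $\sigma=s\theta^{1-q}$ and $\alpha=u\theta$, the condition reads $u^qs=u$. Since $s$ is a unit, $\bL$ is a locally free $\bF_q$-module of rank one, and
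\begin{equation}\label{e-L}
\bL\otimes_{\bF_q}\cO_U=\omega_U.
\end{equation}
For $h\in\cO_U$ and $\alpha\in\bL$, formula \eqref{e-duality} gives
\begin{equation}\label{e-cartier}
\mathsf{C}^e(h\alpha)=\mathsf{C}^e(hu^qs\theta)=\phi(h)\alpha.
\end{equation}
Taking $h=1$ and applying Lemma \ref{l-coefficients}, we obtain an injection
\[
\iota\colon\bL\to\cN^n_1,
\]
which we call the \textit{volume form} of the datum.

The non-zero sections of $\bL$ form an $\bF_q^\times$-torsor. Via the Teichm\"uller map $\bF_q^\times\to\Lambda_r^\times$ it defines a locally free $\Lambda_r$-module $\bL_r$ of rank one. We have $\bL_1=\bL$ and $\bL_{r+1}/p^r=\bL_r$.

\begin{definition}
A split datum $(V,U,\sigma)$ is \textit{liftable} if for every $r\geq1$ there exist an \'etale cover $V'\to V$ and a $\Lambda_r$-linear map
\[
\beta\colon\bL_r\to\cN^n_r\quad\text{on }U'\coloneqq U\times_VV'
\]
whose reduction modulo $p$ is $\iota$.
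\end{definition}

The cover is required to be \'etale over all of $V$, and not only over $U$. This is what will allow us to bound poles along $V\setminus U$.

\subsection{The obstruction group}

Let $\cK\coloneqq\cHom_{\bF_q}(\bL,\cN^n_1)$. By Theorem \ref{t-logDRW}(a) there are exact sequences
\begin{equation}\label{e-obstruction}
0\to\cK\to\cHom_{\Lambda_{r+1}}(\bL_{r+1},\cN^n_{r+1})\to\cHom_{\Lambda_r}(\bL_r,\cN^n_r)\to0.
\end{equation}
Thus the obstruction to lifting a map $\bL_r\to\cN^n_r$ by one step lies in $H^1(U,\cK)$. For a scheme $Y$ with a splitting $\phi$, consider the complex
\[
\cC_Y\coloneqq\bigl[\cO_Y\xrightarrow{1-\phi}\cO_Y\bigr]
\]
in degrees $0$ and $1$. Applying $\cHom_{\bF_q}(\bL,-)$ to the sequence in Lemma \ref{l-coefficients}, and using \eqref{e-L} and \eqref{e-cartier}, we see that $\cC_U$ is a resolution of $\cK$. Hence
\begin{equation}\label{e-K}
H^1(U,\cK)=H^1(U,\cC_U).
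\end{equation}

\begin{lemma}\label{l-excision}
Let $Y$ be a normal variety, let $D$ be an effective Cartier divisor on $Y$, and let $\phi$ be a splitting such that $\phi(\cO_Y(D))\subseteq\cO_Y$. Set $Y_0\coloneqq Y\setminus\Supp D$. Then the restriction $H^i(Y,\cC_Y)\to H^i(Y_0,\cC_{Y_0})$ is an isomorphism for all $i$.
\end{lemma}

\begin{proof}
The inclusion $j\colon Y_0\to Y$ is affine, so $Rj_*\cO_{Y_0}=j_*\cO_{Y_0}=\bigcup_m\cO_Y(mD)$. It is therefore enough to prove that $1-\phi$ is bijective on $j_*\cO_{Y_0}/\cO_Y$.

Let $c$ be a local equation of $D$, and let $h\in\cO_Y(mD)$ with $m\geq1$. Then $c^{q(m-1)}h\in\cO_Y(D)$, so
\[
c^{m-1}\phi(h)=\phi(c^{q(m-1)}h)\in\cO_Y.
\]
Thus $\phi$ lowers the order of the pole along $D$, and it is locally nilpotent on $j_*\cO_{Y_0}/\cO_Y$. The inverse of $1-\phi$ is $\sum_{l\geq0}\phi^l$.
\end{proof}

\begin{lemma}\label{l-proper}
Let $X$ be a projective variety with a splitting $\phi$. Then the inclusion of constants $\bF_q\to\cC_X$ induces isomorphisms $H^i(X,\bF_q)\simeq H^i(X,\cC_X)$.
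\end{lemma}

\begin{proof}
The Artin--Schreier complex $[\cO_X\xrightarrow{1-F^e}\cO_X]$ is a resolution of $\bF_q$. Since $\phi\circ F^e=1$, we have $-\phi\circ(1-F^e)=1-\phi$. So the identity in degree $0$ and $-\phi$ in degree $1$ define a map from this complex to $\cC_X$. By the five lemma, it suffices to show that $\phi$ is bijective on each $H^i(X,\cO_X)$. On this finite-dimensional space $F^e$ is semilinear and injective, hence bijective because $k$ is perfect. Its inverse is $\phi$.
\end{proof}

\subsection{Lifting the volume form}

\begin{proposition}\label{p-lift}
Consider a pair $(X,\phi)$ where
\begin{itemize}
\item $X$ is a normal projective variety with smooth locus $V$,
\item $\phi$ is an adapted splitting of $X$, corresponding to $\sigma\in H^0(V,\omega_V^{1-q})$.
\end{itemize}
Let $U\coloneqq V\setminus\Supp\Div(\sigma)$. Then the split datum $(V,U,\sigma)$ is liftable.
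\end{proposition}

\begin{proof}
Let $H$ be as in the definition of an adapted splitting, and let $X_0\coloneqq X\setminus\Supp H$. Then $X_0$ is smooth. As $\Div(\sigma)\geq H|_V$, the open set $U$ is the complement in $X_0$ of the Cartier divisor $\Div(\sigma)|_{X_0}$. By Lemma \ref{l-proper}, two applications of Lemma \ref{l-excision}, and \eqref{e-K}, we get isomorphisms
\[
H^1(X,\bF_q)\simeq H^1(X,\cC_X)\simeq H^1(X_0,\cC_{X_0})\simeq H^1(U,\cK).
\]
They are compatible with pull-back to \'etale covers of $X$. Every $\bF_q$-torsor on $X$ becomes trivial on an \'etale cover. Consequently every class in $H^1(U,\cK)$ is killed by an \'etale cover of $X$.

We now argue by induction on $r$, starting from $\iota$. Suppose that $\iota$ lifts to level $r$ over the preimage of $U$ in an \'etale cover $X_r\to X$. The previous paragraph applies to $X_r$ with the induced splitting. Hence the obstruction coming from \eqref{e-obstruction} vanishes on some \'etale cover $X_{r+1}\to X_r$, and there $\iota$ lifts to level $r+1$. Restricting the covers to $V$ finishes the proof.
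\end{proof}

\begin{proposition}\label{p-lift-relative}
Consider a fibration $\pi\colon X\to C$ where
\begin{itemize}
\item $X$ is a normal projective variety with smooth locus $V$,
\item the generic fibre $X_\eta$ is regular and $F$-split, and $H^1(X_\eta,\cO_{X_\eta})=0$.
\end{itemize}
Then there are a dense affine open subset $S\subseteq C$ with $\pi^{-1}(S)\subseteq V$ and a liftable split datum $(V,U,\sigma)$, such that $\Delta$ is effective on $\pi^{-1}(S)$ and $U=\pi^{-1}(S)\setminus\Supp\Delta$.
\end{proposition}

\begin{proof}
A splitting $\phi$ of $X_\eta$ corresponds to a rational section $\sigma$ of $\omega_V^{1-q}$ whose poles do not dominate $C$. The singular locus of $X$ does not dominate $C$ either, and $R^1\pi_*\cO_X$ is a torsion sheaf. So we can choose an affine $S$ such that $X_S\coloneqq\pi^{-1}(S)$ is smooth, $\sigma$ is regular on $X_S$, and $H^1(X_S,\cO_{X_S})=0$. Define $U$ as in the statement. By \eqref{e-K} and Lemma \ref{l-excision},
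\[
H^1(U,\cK)=H^1(X_S,\cC_{X_S})=\operatorname{coker}\bigl(1-\phi\colon\cO(S)\to\cO(S)\bigr).
\]
We claim that this group is zero. By \eqref{e-obstruction}, the datum is then liftable with $V'=V$.

Let $B\coloneqq C\setminus S$, viewed as a reduced divisor. The map $\phi$ extends to a $q^{-1}$-linear endomorphism of $k(C)$. For $b\in B$, the $\cO_{C,b}$-module $\phi(\cO_{C,b})$ is finitely generated, because Frobenius is finite. Hence there is a constant $N_0$ such that
\[
\ord_b\phi(h)\geq\frac{\ord_b h}{q}-N_0\qquad\text{for all }h\in k(C),\ b\in B.
\]
It follows that $\cO(S)$ is the union of the finite-dimensional subspaces $H^0(C,mB)$, and that these are stable under $\phi$ for $m\gg0$. Such a subspace is the direct sum of a part on which $\phi$ is nilpotent and a part on which it is bijective. On the first part $1-\phi$ is invertible. The second has a basis of $\phi$-fixed vectors by Lang's theorem, and in this basis $1-\phi$ acts on each coordinate by the surjection $a\mapsto a-a^{1/q}$. This proves the claim.
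\end{proof}

\section{Divided Jacobians}

The next theorem is Step (3). It takes the place of generic smoothness.

\begin{theorem}\label{t-jacobian}
Consider $(V,U,\sigma)$ and $\mu\colon Y\to V$, where
\begin{itemize}
\item $(V,U,\sigma)$ is a liftable split datum with $\dim V=n$,
\item $\mu$ is a dominant morphism from a smooth variety.
\end{itemize}
Let
\[
P\coloneqq\sum_E\bigl(1-\lceil\ord_E\mu^*\Delta\rceil\bigr)E,
\]
where $E$ runs over the prime divisors of $Y$ contained in $\mu^{-1}(V\setminus U)$. Then there are an \'etale cover $\rho\colon Y'\to Y$ and, setting $\mu'\coloneqq\mu\circ\rho$, a non-zero $\cO_{Y'}$-linear map
\[
J\colon\mu'^*\omega_V\to\Omega^n_{Y'}(\rho^*P)
\]
such that $d(x\circ\mu')\wedge J=0$ for every local function $x$ on $V$.
\end{theorem}

\begin{proof}
Let $Y_U\coloneqq\mu^{-1}(U)$.

\smallskip
\noindent\textit{Choice of the level.}
Pick a closed point $y$ of the generic fibre of $\mu$. Let $K$ be the separable closure of $k(U)$ in the finite extension $k(y)$, and choose $a\geq0$ with $k(y)^{p^a}\subseteq K$. The homomorphism $k(y)\to K$ given by $z\mapsto z^{p^a}$ spreads out. We get a smooth variety $T$, an \'etale morphism $\epsilon\colon T\to U$, and a morphism of $\bF_p$-schemes $h\colon T\to Y_U$ such that
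\[
\mu\circ h=F^a\circ\epsilon.
\]
Set $r\coloneqq an+1$. Choose an \'etale cover $V'\to V$ and a lift $\beta\colon\bL_r\to\cN^n_r$ of $\iota$ on $U'$. Let $Y'$ be a connected component of $Y\times_VV'$, let $Y'_U\subseteq Y'$ be the preimage of $U$, and let $\lambda\colon Y'_U\to U'$ be the projection. Pulling back $\beta$ gives a map
\[
\gamma\coloneqq\lambda^*\beta\colon\lambda^{-1}\bL_r\to\cN^n_r\qquad\text{on }Y'_U.
\]

\smallskip
\noindent\textit{Non-vanishing.}
We claim that $\gamma\neq0$. After replacing $T$ by an \'etale cover, $h$ lifts to $h'\colon T\to Y'_U$. Since $U'\to U$ is \'etale, the Frobenius of $U'$ is the base change of that of $U$. Therefore $\epsilon$ lifts to an \'etale morphism $\epsilon'\colon T\to U'$ with $\lambda\circ h'=F^a\circ\epsilon'$. As $F^*$ acts on $\cN^n_r$ by $p^n$, we obtain
\[
h'^*\gamma=\epsilon'^*(p^{an}\beta)=\up^{r-1}(\epsilon'^*\iota).
\]
Both $\up^{r-1}$ and $\iota$ are injective and $\epsilon'$ is \'etale, so this is non-zero.

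\smallskip
\noindent\textit{Division.}
For $0\leq j\leq r$, let $\gamma_j\colon\lambda^{-1}\bL_j\to\cN^n_j$ be the reduction of $\gamma$. Let $l$ be the largest index with $\gamma_l=0$, so that $0\leq l<r$. By Theorem \ref{t-logDRW}(a), there is a unique map
\[
\bar\gamma\colon\lambda^{-1}\bL\to\cN^n_1\qquad\text{with}\qquad\gamma_{l+1}=\up^l\bar\gamma,
\]
and $\bar\gamma\neq0$. By Lemma \ref{l-coefficients} we have $\cN_1^n\subseteq\Omega^n_{Y'_U}$. So by \eqref{e-L}, the map $\bar\gamma$ extends to a non-zero linear map
\[
J\colon\mu'^*\omega_V|_{Y'_U}\to\Omega^n_{Y'_U}.
\]

\smallskip
\noindent\textit{The wedge identity.}
Let $x$ be a local unit on $U$ and let $\alpha$ be a local section of $\bL_r$. The product $\dlog[x]\cdot\beta(\alpha)$ is zero, because $\cN_r^{n+1}=0$ on the $n$-dimensional variety $U'$. Pulling back by $\lambda$ and reducing to level $l+1$, we find
\[
\up^l\bigl(\dlog(x\circ\mu')\wedge\bar\gamma(\bar\alpha)\bigr)=0,
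\]
where $\bar\alpha$ is the reduction of $\alpha$. Since $\up^l$ is injective, $d(x\circ\mu')\wedge J=0$. The differentials of units generate $\Omega^1_U$, so the same identity of rational forms holds for every local function $x$ on $V$.

\smallskip
\noindent\textit{Poles.}
Let $E$ be a prime divisor of $Y'$ contained in $Y'\setminus Y'_U$. Let $\theta$ generate $\omega_V$ at the image of the generic point of $E$, write $\sigma=s\theta^{1-q}$, and set
\[
b\coloneqq\ord_E\mu'^*\Delta=\frac{\ord_E(s\circ\mu')}{q-1}.
\]
Consider the Kummer extension $L\coloneqq k(Y')(u)$ with $u^{q-1}=(s\circ\mu')^{-1}$, and a divisor $\widetilde E$ above $E$ on the normalisation of $Y'$ in $L$. Over $L$ the form $u\theta$ is a section of $\lambda^{-1}\bL$, so $uJ(\theta)=\bar\gamma(u\theta)$ is a section of $\cN^n_1$. By Theorem \ref{t-logDRW}(c), it is an $\bF_q$-linear combination of forms $\dlog a_1\wedge\dots\wedge\dlog a_n$ with $a_j\in L^\times$. In particular it lies in $\Omega^n(\log\widetilde E)$ at the generic point of $\widetilde E$.

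The extension $L/k(Y')$ is Galois of degree prime to $p$, hence tamely ramified along $E$. Thus a basis of $\Omega^n(\log E)$ at the generic point of $E$ pulls back to a basis of $\Omega^n(\log\widetilde E)$. The function $u$ has order $-b$ for the valuation extending $\ord_E$. It follows that the coefficients of $J(\theta)$ in such a basis have order at least $b$ along $E$. They belong to $k(Y')$, so their order is at least $\lceil b\rceil$. Since $\Omega^n(\log E)\subseteq\Omega^n(E)$, the form $J(\theta)$ has order at least $\lceil b\rceil-1$ as a rational section of $\Omega^n_{Y'}$.

Because $\rho$ is \'etale, $1-\lceil b\rceil$ is the coefficient of $E$ in $\rho^*P$. So $J$ is a regular map to $\Omega^n_{Y'}(\rho^*P)$ in codimension one, and therefore on all of the smooth variety $Y'$.
\end{proof}

\section{Proof of the main theorems}

We first carry out Step (4), which does not involve Frobenius.

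\begin{lemma}\label{l-count}
Consider $(V,M,A,\rho,J)$ where
\begin{itemize}
\item $V$ is a smooth quasi-projective variety of dimension $n$,
\item $M\subseteq\Hom(C,V)$ is a smooth family, with evaluation map $\mu$,
\item $A$ is a divisor on $C$, and $\rho\colon Y'\to M\times C$ is an \'etale cover,
\item $J\colon\rho^*\mu^*\omega_V\to\Omega^n_{Y'}(\rho^*(M\times A))$ is a non-zero linear map.
\end{itemize}
Assume that $d(x\circ\mu\circ\rho)\wedge J=0$ for every local function $x$ on $V$. Then
\[
\dim M\leq-K_V\cdot M+n+\deg A+\max\{0,2g-3\}.
\]
\end{lemma}

\begin{proof}
Let $m\coloneqq\dim M$. Since $\rho$ is \'etale, we have
\[
\Omega^n_{Y'}=\rho^*\bigl(\Omega^n_M\boxtimes\cO_C\bigr)\oplus\rho^*\bigl(\Omega^{n-1}_M\boxtimes\omega_C\bigr).
\]
Write $J=J_0+J_1$ and $d=d_M+d_C$ accordingly. Let $i=0$ if $J_0\neq0$, and let $i=1$ otherwise. In both cases $J_i\neq0$, and the part of degree $i$ along $C$ of our assumption reads
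\begin{equation}\label{e-wedge}
d_M(x\circ\mu)\wedge J_i=0.
\end{equation}
Choose $f\in M(k)$ and a connected component $C'$ of $\rho^{-1}(\{f\}\times C)$ on which $J_i$ is not identically zero. The induced map $\tau\colon C'\to C$ is an \'etale cover, say of degree $\delta$.

For $t\in C(k)$, let $W_t\subseteq T^*_fM$ be the subspace consisting of the covectors $d_M(x\circ\mu)|_{(f,t)}$, where $x\in\cO_{V,f(t)}$. As $M$ is a subscheme of $\Hom(C,V)$, the space $T_fM$ is a subspace of $H^0(C,f^*T_V)$. A tangent vector is annihilated by $W_t$ exactly when the corresponding section vanishes at $t$. Hence the spaces $W_t$ span $T^*_fM$ as $t$ runs through any infinite subset of $C(k)$. Proceeding one point at a time, we can therefore choose \textit{distinct} points $t_1,\dots,t_m$ and covectors $\xi_j\in W_{t_j}$ which form a basis of $T^*_fM$.

Now expand
\[
J_i|_{C'}=\sum_{|I|=n-i}s_I\otimes\xi_I,\qquad s_I\in H^0\bigl(C',\tau^*(f^*\omega_V^{-1}\otimes\omega_C^{\otimes i}(A))\bigr),
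\]
where $I\subseteq\{1,\dots,m\}$ and $\xi_I=\bigwedge_{j\in I}\xi_j$. By \eqref{e-wedge}, we have $\xi_j\wedge J_i=0$ at each of the $\delta$ points of $C'$ above $t_j$. This means that $s_I$ vanishes at these points whenever $j\notin I$. Pick $I$ with $s_I\neq0$. It has at least $\delta(m-n+i)$ zeros, so
\[
\delta(m-n+i)\leq\delta\bigl(-K_V\cdot M+i(2g-2)+\deg A\bigr).
\]
Thus $m\leq-K_V\cdot M+n+\deg A+i(2g-3)$.
\end{proof}

The following statement contains Theorem \ref{t-main-intro}.

\begin{theorem}\label{t-main}
Consider a pair $(X,M)$ where
\begin{itemize}
\item $X$ is a normal projective variety of dimension $n$ with an adapted splitting, for example a smooth $F$-split variety or a globally $F$-regular variety,
\item $M\subseteq\Hom(C,V)$ is a dominant family, where $V$ is the smooth locus of $X$.
\end{itemize}
Then
\[
\dim M\leq-K_X\cdot M+n+\max\{0,2g-3\}.
\]
Furthermore, if $C=\bP^1$ and $M$ is an irreducible component, then $\dim M=-K_X\cdot M+n$.
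\end{theorem}

\begin{proof}
We may replace $M$ by its smooth locus. By Proposition \ref{p-lift}, there is a liftable split datum $(V,U,\sigma)$ with $\Delta\geq0$ and $V\setminus U=\Supp\Delta$. We apply Theorem \ref{t-jacobian} to the evaluation map $\mu\colon M\times C\to V$. Every prime divisor $E\subseteq\mu^{-1}(V\setminus U)$ has $\ord_E\mu^*\Delta>0$, so $P\leq0$. The inequality now follows from Lemma \ref{l-count} with $A=0$. For the last assertion, combine it with the lower bound in Theorem \ref{t-deformation}.
\end{proof}

\begin{theorem}\label{t-sections}
Consider a fibration $\pi\colon X\to C$ where
\begin{itemize}
\item $X$ is a normal projective variety with smooth locus $V$,
\item the generic fibre $X_\eta$ is regular and $F$-split, and $H^1(X_\eta,\cO_{X_\eta})=0$.
\end{itemize}
Then there is a constant $c$ such that every dominant family $M\subseteq\Hom(C,V)$ of sections of $\pi$ satisfies
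\[
\dim M\leq-K_{X/C}\cdot M+c.
\]
\end{theorem}

\begin{proof}
Let $S$ and $(V,U,\sigma)$ be as in Proposition \ref{p-lift-relative}, and let $B\coloneqq C\setminus S$. The negative part of $\Delta$ lies over $B$, so there is an integer $N\geq0$ with $\Delta+N\pi^*B\geq0$ on $V$. These choices do not depend on $M$.

We may assume that $M$ is smooth. Apply Theorem \ref{t-jacobian} to $\mu\colon M\times C\to V$, and let $E$ be a prime divisor contained in $\mu^{-1}(V\setminus U)$. If $E$ meets $M\times S$, its generic point maps into $\Supp\Delta\cap\pi^{-1}(S)$, where $\Delta$ is effective. So $\ord_E\mu^*\Delta>0$. Otherwise $E=M\times\{b\}$ for some $b\in B$. Since $M$ parametrises sections, $\mu^*\pi^*B=M\times B$, and thus $\ord_E\mu^*\Delta\geq-N$.

We conclude that $P\leq M\times A$ with $A\coloneqq(N+1)B$. Lemma \ref{l-count} gives
\[
\dim M\leq-K_X\cdot M+\dim X+(N+1)\deg B+\max\{0,2g-3\}.
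\]
As $-K_X\cdot M=-K_{X/C}\cdot M-(2g-2)$, the theorem follows.
\end{proof}

Together with the lower bound in Theorem \ref{t-deformation}, this proves Theorem \ref{t-sections-intro}.

\begin{remark}
Resolution of singularities is not needed in order to apply Theorem \ref{t-sections}. By N\'eron smoothening (\cite[Section 3.1, Theorem 3]{BLR}), every smooth projective variety over $k(C)$ has a normal projective model over $C$ all of whose sections lie in the smooth locus.
\end{remark}

\section{Comparison with characteristic zero}

\subsection{Consequences of the dimension formula}

We first apply Theorem \ref{t-main} to reductions modulo $p$. A normal complex projective variety $X$ is \textit{of Fano type} if there is an effective $\mathbf{Q}$-divisor $\Gamma$ such that $(X,\Gamma)$ is klt and $-(K_X+\Gamma)$ is ample.

\begin{corollary}\label{c-reduction}
Let $X$ be a complex projective variety of Fano type, and let $\mathcal{X}\to\Spec R$ be a model over a finitely generated subring $R\subseteq\mathbf{C}$. There is a dense open subset of $\Spec R$ with the following property. On the smooth locus of the geometric fibre over any of its closed points, all dominant components of the space of rational curves, of all degrees, have the expected dimension.
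\end{corollary}

\begin{proof}
By \cite[Theorem 5.1]{SS}, these fibres are globally $F$-regular over a dense open subset. Apply Theorem \ref{t-main}.
\end{proof}

The next two statements are usually deduced from freeness. They only need the dimension formula.

\begin{corollary}
Let $X$ be a smooth projective $F$-split variety of dimension $n$.
\begin{enumerate}
\item[(a)] Let $M$ be a component of $\Hom(\bP^1,X)$ consisting of non-constant maps, such that $M\times(\bP^1)^m\to X^m$ is dominant for some $m\geq1$. Then
\[
-K_X\cdot M\geq(m-1)(n-1)+2.
\]
\item[(b)] Assume that $k$ is uncountable, and let $x\in X$ be a very general point. For any $f_1,f_2\colon\bP^1\to X$ with $f_1(0)=f_2(0)=x$, the map from a nodal curve obtained by gluing $f_1$ and $f_2$ at $0$ deforms to a map from $\bP^1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), the map $M\times(\bP^1)^m\to X^m$ is constant on the orbits of $\mathrm{PGL}_2$, which have dimension three. Hence $\dim M+m-3\geq mn$, and we conclude by Theorem \ref{t-main}.

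For (b), let $d_i\coloneqq\deg f_i^*(-K_X)$. The scheme $\Hom(\bP^1,X)$ has countably many components. Since $x$ is very general, Theorem \ref{t-main} shows that the space of maps sending $0$ to $x$ has dimension $d_i$ at $f_i$. If $C_0$ denotes the nodal curve, then $\Hom(C_0,X)$ has dimension at most $d_1+d_2+n$ at the glued map. Choose a smoothing of $C_0$ over a smooth curve $T$. By \cite[II.1.7]{Kol}, the relative space of maps to $X$ has dimension at least $d_1+d_2+n+1$ at the glued map. So one of its components through that point dominates $T$.
\end{proof}

\subsection{A dominant component without free curves}

The following example is modelled on Tyomkin's toric surfaces whose general curves are not nodal (\cite{Tyo}).

\begin{proposition}\label{p-nonfree}
For every $p$ there is a smooth projective globally $F$-regular surface $X$ with a dominant component $M$ of $\Hom(\bP^1,X)$ which contains no free curve, and along which $\Hom(\bP^1,X)$ is generically non-reduced.
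\end{proposition}

\begin{proof}
Let $x,y$ be coordinates on $\bG_m^2$, and label toric divisors by $(\ord x,\ord y)$. Take a smooth projective toric surface whose fan contains the rays
\[
(1,0),\qquad(1,p),\qquad(-p-1,-p).
\]
Choose distinct $c_1,\dots,c_p\in k^\times$, and let $X$ be the blow-up of the points $y=c_i^p$ on the divisor $(1,0)$. Let $D$ be the strict transform of the toric boundary. Setting $G(y)\coloneqq\prod_i(y-c_i^p)$, we have
\[
X\setminus D=\{xz=G(y)\}\subseteq\bA^2_{x,z}\times\bG_m,
\]
which is smooth and affine. The form $\theta\coloneqq\dlog x\wedge\dlog y$ has divisor $-D$ and is fixed by $\mathsf{C}$. So $\sigma\coloneqq\theta^{1-p}$ defines a splitting with $\Div(\sigma)=(p-1)D\geq D$. By \cite[Theorem 3.9]{SS}, a normal variety is globally $F$-regular if it has a splitting which extends to $F^e_*\cO_X(D)$ for an effective divisor $D$ with smooth affine complement. Thus $X$ is globally $F$-regular.

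Let $Q(t)\coloneqq\prod_i(t-c_i)$, so that $Q(t)^p=G(t^p)$. For $a\in k^\times$, define $f_a\colon\bP^1\to X$ by
\[
x=a\,t\,Q(t),\qquad z=a^{-1}t^{-1}Q(t)^{p-1},\qquad y=t^p.
\]
This curve meets $D$ only at $t=0$ and $t=\infty$. There it crosses the open orbits of the divisors $(1,p)$ and $(-p-1,-p)$ transversally. Its anticanonical degree is therefore $2$. The maps $f_a$ and their reparametrisations form an irreducible dominant set of dimension $4$. By Theorem \ref{t-main}, this set is dense in a component $M$.

The order of $y$ along each of these two divisors is divisible by $p$. So $\dlog y$ is regular near the image of $f_a$, and it gives a non-zero section of $f_a^*\Omega^1_X$. Since $G'(y)\,dy=x\,dz+z\,dx$, this section vanishes at the points $t=c_i$, where $x=z=0$. Hence $f_a^*T_X$ has a quotient line bundle of degree at most $-p$, and $f_a$ is not free. Freeness is an open condition, so $M$ contains no free curve.

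Finally, the kernel of this quotient has degree at least $p+2$, so
\[
h^0(\bP^1,f_a^*T_X)\geq p+3>4=\dim M.
\]
Thus $\Hom(\bP^1,X)$ is singular at a general point of $M$, and hence non-reduced at its generic point.
\end{proof}

\end{document}
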